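\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\T}{{\bf T}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\bf Totally Anosov actions of Zariski dense groups\\
on odd-dimensional tori are affine}\\
\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A group of homeomorphisms of the torus $\T^d=\R^d/\Z^d$ acts on
$H_1(\T^d)=\Z^d$ through a subgroup of $GL(d,\Z)$, its {\em linear part}.
The global rigidity problem asks when the action is conjugate to an
affine one. A single Anosov diffeomorphism is topologically conjugate to
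its linear part \cite{F}, \cite{M}, but in general not smoothly.
One Anosov element does force a smooth conjugacy for abelian actions
without rank one factors \cite{RH}, \cite{FKS}, \cite{RW}. Under a lifting
hypothesis, it also does so for higher rank lattices \cite{BRW}; see
\cite{Hu}, \cite{KLZ} for earlier results. These theorems depend on
commuting elements or on superrigidity.

A Zariski dense subgroup of $SL(d,\Z)$ may be free, and then neither is
available. Cawley \cite{C} found that such groups still have some
rigidity. She considered smooth actions of non-elementary subgroups of
$SL(2,\Z)$ with two properties: they are topologically conjugate to the
linear action, and all hyperbolic matrices act by Anosov diffeomorphisms.
She proved that the conjugacy is smooth. Gorodnik, Hitchman and Spatzier
\cite{GHS}, following Hitchman's thesis, proved smoothness in every
dimension for Zariski dense groups and actions $C^1$ close to the linear
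one. In these results the topological conjugacy is a hypothesis. Brown
and Shi \cite{BS} have recently produced a simultaneous conjugacy for
certain families of small perturbations, from an equality of Lyapunov
exponents.

We show here that in odd dimensions the second of Cawley's properties
is enough to produce the conjugacy. Call a smooth action on $\T^d$
{\em totally Anosov} if every element with hyperbolic linear part acts by
an Anosov diffeomorphism. Call a subgroup of $GL(d,\Z)$ {\em Zariski
dense} if its Zariski closure contains $SL_d$. The {\em index} of a
hyperbolic matrix is the number of its eigenvalues outside the unit
circle.

\begin{thm}
Let a group $\Gamma$ act on $\T^d$ by $C^\infty$ diffeomorphisms, with
Zariski dense linear part. Suppose that $d$ is odd or, more generally,
that the linear part contains two hyperbolic matrices of different index.
If the action is totally Anosov, then it is $C^\infty$ conjugate to an
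affine action.
\end{thm}

The converse is clear. Nothing is assumed about the group $\Gamma$, about
invariant measures, or about closeness to a linear action. In particular
Theorem 1 is a global rigidity theorem for every thin subgroup of
$SL(d,\Z)$ with $d$ odd, free groups included. For a free group it would
not suffice to assume that finitely many elements are Anosov, since that
is an open condition on the generators.

The substance of Theorem 1 is topological. If the hyperbolic elements can
be linearized one at a time, then they can be linearized all at once.

\begin{thm}
Let a group act on $\T^d$ by homeomorphisms, with linear part as in
Theorem 1. Suppose that each element with hyperbolic linear part is
topologically conjugate to its linear part. Then the action is
topologically conjugate to an affine action.
\end{thm}

This may be compared with Solodov's theorem on groups of homeomorphisms of
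the line whose elements have at most one fixed point; see \cite{FF}.
In dimension three there is a consequence with no algebraic hypothesis.

\begin{thm}
Let $\Gamma$ be a non-cyclic group of $C^\infty$ diffeomorphisms of a
closed connected $3$-manifold, all of whose non-trivial elements are
Anosov. Then $\Gamma$ is $C^\infty$ conjugate to a group of affine maps
of $\T^3$.
\end{thm}

\head{Remark} The hypothesis on the indices cannot be dropped in any even
dimension. Examples are given in Section 9.

\section{Linear parts and linearizing maps}

We write composition as juxtaposition. A map $F:\R^d\to\R^m$ is
{\em almost linear} if it is the sum of a linear map $\bar F$ and a
continuous $\Z^d$-periodic map. For such maps, $F_n\to F$ means that
$\bar F_n\to\bar F$ and the periodic parts converge uniformly.

Given an action on $\T^d$, let $G$ be the group of all lifts to $\R^d$ of
the maps in the action. It contains the integer translations. Its
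elements are almost linear, and $\bar G=\{\bar g:g\in G\}$ is the linear
part. If $\bar g$ is hyperbolic, then by \cite{F} there is a unique almost
linear map $h_g$ with
\[
\bar h_g=I,\qquad h_g\,g=\bar g\,h_g .
\]
Uniqueness gives $h_{\gamma^{-1}g\gamma}=\bar\gamma^{-1}h_g\gamma$ for
$\gamma\in G$.

Through Section 7 we assume the hypotheses of Theorem 2. If $Y$ lifts a
conjugacy between the torus maps induced by $g$ and $\bar g$, then by
uniqueness $h_g$ is $\bar Y^{-1}Y$ plus a constant. So the hypothesis takes
the following form.
\begin{quote}
$(*)$\quad If $g\in G$ and $\bar g$ is hyperbolic, then $h_g$ is a
homeomorphism. In particular $g$ has exactly one fixed point in $\R^d$.
\end{quote}

Elements $a,b\in G$, with linear parts $A,B$, form a {\em good pair} if
the following hold.
\begin{enumerate}
\item For some $k$ with $2\le k\le d-1$, the eigenvalues of $A$ and $B$ are
\begin{gather*}
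\alpha_1>\dots>\alpha_k>1>\alpha_{k+1}>\dots>\alpha_d>0,\\
\beta_1>\dots>\beta_{k-1}>1>\beta_k>\dots>\beta_d>0 .
\end{gather*}
\item The characteristic polynomial of $A$ has Galois group $S_d$ over
$\Q$, and that of $B$ has Galois group $S_d$ over
$\Q(\alpha_1,\dots,\alpha_d)$.
\end{enumerate}
A good pair stays good when $a$ and $b$ are conjugated separately in $G$.
Let $(e_i)$ and $(f_i)$ be eigenbases of $A$ and $B$, with dual bases
$(\bar u_i)$ and $(\bar v_i)$. Put
\[
u_i=\bar u_i h_a,\qquad v_i=\bar v_i h_b .
\]
These are two global coordinate systems on $\R^d$, with
$u_ia=\alpha_iu_i$ and $v_ib=\beta_iv_i$. We write
$u^+=(u_1,\dots,u_k)$ and $u^-=(u_{k+1},\dots,u_d)$.

The pair is {\em in general position} if any $d$ of the $2d$ vectors
$e_i,f_j$ are linearly independent. Equivalently, all minors of the matrix
$(\bar v_i(e_j))$ are non-zero; equivalently, any $d$ of the covectors
$\bar u_i,\bar v_j$ are independent. General position of
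$(\gamma^{-1}a\gamma,\delta^{-1}b\delta)$ is a non-empty Zariski open
condition on $\bar\gamma\bar\delta^{-1}$. The coordinates belonging to this
pair are $u_i\gamma$ and $v_j\delta$.

\section{The main argument}

As in \cite{C}, we compare the invariant foliations of two different
hyperbolic elements. In this section we state the steps and deduce
Theorems 1 and 2. The steps are proved in Sections 4 to 8.

\begin{lem}
$G$ contains a good pair.
\end{lem}

Let $(a,b)$ be a good pair in general position. There are $k$ coordinates
expanded by $a$ and $d-k+1$ coordinates contracted by $b$, which makes
$d+1$ functions on $\R^d$. Their linear parts satisfy one relation. That
is, there are unique numbers $s_i$, all non-zero, such that
\begin{equation}\label{defect}
\varphi=v_k-\sum_{i\le k}s_iu_i-\sum_{j>k}s_jv_j
\end{equation}
is periodic. We call $\varphi$ the {\em defect} of the pair. The heart of
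the paper is the following.

\begin{prop}
The defect of a good pair in general position is constant.
\end{prop}

Here is the reason. Since $\alpha_k>1>\beta_k$, there are long words in $a$
and $b$ whose linear parts are hyperbolic but have an eigenvalue very near
$1$. In the corresponding direction the fixed point equation is dominated
by $\varphi$. If $\varphi$ oscillates, there are two fixed points,
contrary to $(*)$. The use of almost neutral elements goes back to the
Weyl chamber walls of Katok and Spatzier \cite{KS}. Producing them by
alternating between two indices is familiar from heterodimensional cycles
\cite{BD}.

The difficulty is that nothing is known about the relative position of the
two coordinate systems. We would like to use the mixed coordinates
\[
\Phi=(u_1,\dots,u_k,v_{k+1},\dots,v_d):\R^d\to\R^d,
\]
but a priori $\Phi$ may have large fibers, and $\varphi$ could oscillate
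inside them without creating fixed points. In Section 4 we show that
$\Phi$ is at least a limit of homeomorphisms. Proposition 1 is then the
combination of two lemmas.

\begin{lem}
There is a number $r$ such that $\varphi$ takes the value $r$ on every
fiber of $\Phi$.
\end{lem}

\begin{lem}
For such a number $r$, we have $\varphi\equiv r$.
\end{lem}

\head{Proof of Theorem 2, assuming Lemma 1 and Proposition 1}
Let $\mathcal F$ be the vector space of almost linear functions
$\R^d\to\R$ modulo constants. The group $G$ acts on $\mathcal F$ on the
right, by composition. Fix a good pair and put
\[
U=\spn(u_1,\dots,u_k),\qquad V=\spn(v_k,\dots,v_d).
\]
Taking linear parts maps these subspaces of $\mathcal F$ isomorphically
onto subspaces $\bar U,\bar V$ of $(\R^d)^*$. If
$(\gamma^{-1}a\gamma,\delta^{-1}b\delta)$ is in general position, then
$\bar U\bar\gamma\cap\bar V\bar\delta$ is a line. Proposition 1 says that
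$U\gamma\cap V\delta$ is non-zero, so it maps onto that line.

We claim that the $G$-invariant space $W=\sum_{\gamma\in G}U\gamma$ has
finite dimension. By Zariski density we can choose
$\delta_1,\dots,\delta_k\in G$ so that the pairs
$(a,\delta_i^{-1}b\delta_i)$ are in general position and the lines
$\bar U\cap\bar V\bar\delta_i$ span $\bar U$. Let $\Omega$ be the set of
$\bar\gamma\in\bar G$ for which the same two statements hold with
$\gamma^{-1}a\gamma$ and $\bar U\bar\gamma$ in place of $a$ and $\bar U$.
This is a Zariski open neighborhood of $I$ in $\bar G$. For
$\bar\gamma\in\Omega$ the spaces $U\gamma\cap V\delta_i$ span $U\gamma$, so
$U\gamma\subset\sum_iV\delta_i$. The Zariski topology is quasi-compact, so
finitely many translates $\Omega\bar\gamma_j$ cover $\bar G$. Hence
$W\subset\sum_{i,j}V\delta_i\gamma_j$, which proves the claim.

The periodic elements of $W$ form an $a$-invariant subspace. Composing
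with $h_a^{-1}$, we get a finite dimensional $A$-invariant space of
continuous functions on $\T^d$ modulo constants. Since $A$ is mixing, this
space is zero. So $W$ injects into $(\R^d)^*$, and it maps onto
$(\R^d)^*$ because $\bar G$ is irreducible.

Choose $H:\R^d\to\R^d$ with components in $W$ and with $\bar H=I$. For
$g\in G$ the components of $Hg-\bar gH$ are periodic and lie in $W$.
They are therefore constant:
\begin{equation}\label{conj}
Hg=\bar gH+c(g).
\end{equation}
Adding a constant to $H$, we arrange that $c(a)=0$. Then $H=h_a$, which is
a homeomorphism. It descends to the required conjugacy. \done

By \cite{F}, \cite{M}, an Anosov diffeomorphism of $\T^d$ has hyperbolic
linear part and is topologically conjugate to it. So Theorem 1 follows
from Theorem 2 and the next statement. It is the regularity theorem of
\cite{C} and \cite{GHS} in the form that we need.

\begin{prop}
Consider a $C^\infty$ action on $\T^d$ with Zariski dense linear part and
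with an Anosov element. An almost linear homeomorphism $H$ satisfying
$\bar H=I$ and {\rm(\ref{conj})} is a $C^\infty$ diffeomorphism.
\end{prop}

\section{Mixed coordinates are limits of homeomorphisms}

Call an almost linear map $F:\R^d\to\R^d$ {\em monotone} if $\bar F$ is
invertible and $F$ is a uniform limit of homeomorphisms of $\R^d$.
Monotone maps are proper. They stay monotone when composed on the right
with elements of $G$, or on the left with invertible linear maps. If
monotone maps $F_n$ converge to $F$ and $\bar F$ is invertible, then $F$ is
monotone, because $\bar F\bar F_n^{-1}F_n\to F$ uniformly.

\begin{lem}
For $\gamma,\delta\in G$, the map $(u^+\gamma,u^-\delta)$ is monotone
whenever its linear part is invertible. The map $\Phi$ is monotone.
\end{lem}

\head{Proof} We may assume $\delta=1$. Put
$F=(F^+,F^-)=(u^+\gamma,u^-)$ and $w=a^n\gamma$. Since $\bar F$ is
invertible, we can write $u^+=M_1F+p_1$ and $u^-\gamma=M_2F+p_2$, with
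$M_i$ linear and $p_i$ periodic. Let $A_+=\diag(\alpha_i)_{i\le k}$ and
$A_-=\diag(\alpha_i)_{i>k}$. From $u^+w=A_+^nF^+$ and
$F^-w=A_-^nu^-\gamma$ we get
\begin{equation}\label{rec}
F^+=A_+^{-n}(M_1F+p_1)w,\qquad F^-=A_-^{n}(M_2F+p_2)w^{-1}.
\end{equation}
Below, $C>0$ and $\theta<1$ do not depend on $n$. By the linear part of
(\ref{rec}), a bounded orbit $(z_j)_{j\in\Z}$ of $\bar w$ satisfies
$\sup|\bar Fz_j|\le C\theta^n\sup|\bar Fz_j|$. So for large $n$ there is no
non-zero bounded orbit, and $\bar w$ is hyperbolic. By $(*)$, the map
$F_n=\bar Fh_w$ is then a homeomorphism. It satisfies (\ref{rec}) with
$p_1=p_2=0$, and $F-F_n$ is periodic. Subtraction gives
\[
\sup|F-F_n|\le C\theta^n\,(\sup|F-F_n|+1).
\]
Thus $F_n\to F$ uniformly.

For the second assertion, note that $u^--\bar u^-h_b$ is periodic.
Therefore
\[
u^-b^{-m}=\sum_j\beta_j^{-m}v_j\,\bar u^-(f_j)+O(1),
\]
uniformly on $\R^d$ and in $m$. By general position the vectors
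$\bar u^-(f_j)$, $j>k$, form a basis of $\R^{d-k}$. Let $D_m$ be the linear
map taking $(\beta_j^{-m}\bar u^-(f_j))_{j>k}$ to the standard basis. Then
$\|D_m\|=O(\beta_{k+1}^m)$, so
$D_mu^-b^{-m}\to(v_{k+1},\dots,v_d)$. Since $\bar\Phi$ is invertible, the
maps $(u^+,D_mu^-b^{-m})$ are monotone for large $m$, and so is their limit
$\Phi$. \done

We need two properties of monotone maps. They are special cases of
standard facts about cell-like maps \cite{La}.

\begin{lem}
Let $F=(F^+,F^-):\R^d\to\R^k\times\R^{d-k}$ be monotone.
\begin{enumerate}
\item[(a)] The fibers of $F$ are non-empty, compact and connected.
\item[(b)] Suppose that the level set $S=\{F^+=c\}$ is a retract of $\R^d$,
and let $O\subset\R^{d-k}$ be open and convex. Then every continuous map
from a sphere, of any dimension $\ge0$, into $S\cap(F^-)^{-1}(O)$ extends
to a map of the ball into the same set.
\end{enumerate}
\end{lem}

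\head{Proof} Take homeomorphisms $F_n$ with $\sup|F_n-F|<\eta_n\to0$.

(a) Let $B(z,\eta)$ denote a ball. The non-empty connected set
$F_n^{-1}B(z,\eta_n)$ contains $F^{-1}(z)$ and is contained in
$F^{-1}B(z,2\eta_n)$. Since $F$ is proper, the assertion follows.

(b) Let $\sigma$ be the given map. Fix a point of $\{c\}\times O$, and let
$\tau$ and $\tau_n$ be the conical extensions of $F\sigma$ and $F_n\sigma$
with this apex. Then $\sigma_n=F_n^{-1}\tau_n$ extends $\sigma$, and
$F\sigma_n\to\tau$ uniformly. The set $X=F^{-1}(\text{image of }\tau)$ is a
compact subset of $S\cap(F^-)^{-1}(O)$. By properness, the image of
$\sigma_n$ eventually lies in any given neighborhood of $X$. For large $n$,
the composition of $\sigma_n$ with the retraction is the required
extension. \done

\section{The defect takes a common value on all fibers}

We prove Lemma 2. The Galois condition on a good pair is used only through
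the following lemma, which is proved in Section 7.

\begin{lem}
For a good pair in general position, $\log\alpha_k/\log\beta_k$ is
irrational, and each half of the line
$\ell=\spn(e_k,\dots,e_d)\cap\spn(f_1,\dots,f_k)$ has dense image in
$\T^d$.
\end{lem}

For $t\in\R$ let
\[
\Theta_t=(u_1,\dots,u_{k-1},\ v_k-tu_k,\ v_{k+1},\dots,v_d).
\]
Its linear part is singular exactly when $t=s_k$. Suppose that Lemma 2
fails.

\head{Step 1} {\em There are a compact set $X\subset\R^d$, a point $z^*$
and $\eta>0$ such that every continuous map $\eta$-close to $\Theta_{s_k}$
on $X$ takes each value in $B(z^*,\eta)$ at least twice.}

\medskip
By Lemmas 4 and 5, the sets $\varphi(\Phi^{-1}(z))$ are compact intervals.
They have no common point, so two of them are disjoint. Hence for some $r$
both of the sets
\[
N_\pm=\{z:\ \pm(\varphi-r)>0\text{ on }\Phi^{-1}(z)\}
\]
are non-empty. They are open because $\Phi$ is proper, and they are
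invariant under translation by $\bar\Phi(\Z^d)$. The line $\bar\Phi(\ell)$
is the $k$-th coordinate axis. By Lemma 6 it meets $N_-,N_+,N_-$ at some
heights $y_1<y_2<y_3$. Consider the boxes
\[
Q_j=\{z:\ y_j\le z_k\le y_{j+1},\ \ |z_i|\le\epsilon\text{ for }i\ne k\},
\qquad j=1,2,
\]
with $\epsilon$ so small that the faces at heights $y_1,y_2,y_3$ lie in
$N_-,N_+,N_-$.

Let $\Psi$ be $\Phi$ with its $k$-th component replaced by $\varphi-r$. By
(\ref{defect}), $\Psi$ is $\Theta_{s_k}$ followed by an invertible affine
map. Let $F$ be a homeomorphism sufficiently close to $\Phi$, so that
$\Phi F^{-1}$ is uniformly close to the identity. For $i\ne k$, the $i$-th
component of $\Psi F^{-1}$ has opposite signs on the faces
$z_i=\pm\epsilon$. The $k$-th component has signs $-,+,-$ on the three
faces above. These are strict inequalities on compact sets, so they
persist under small perturbations. By the Poincar\'e--Miranda theorem,
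every map close to $\Psi F^{-1}$ on $Q_1\cup Q_2$ has a zero in the
interior of each box. Take $X=F^{-1}(Q_1\cup Q_2)$.

\head{Step 2} {\em There is $\gamma\in G$ such that
$\bar\gamma e_1,\dots,\bar\gamma e_{k-1},f_k,\dots,f_d$ is a basis, and in
the expansion
\begin{equation}\label{exp}
\bar\gamma e_k=\sum_{i<k}c_i\bar\gamma e_i+\sum_{j\ge k}c_jf_j
\end{equation}
the coefficient $c_k$ is non-zero and has the sign of $s_k$.}

\medskip
Write $\Delta_j$ for the leading principal minor of order $j$. Let
$P=(\bar v_i(e_l))$, so that $P^{-1}=(\bar u_i(f_l))$, and let
$P_\gamma=(\bar v_i(\bar\gamma e_l))$. The vectors in question form a basis
if $\Delta_{k-1}(P_\gamma)\ne0$. Applying $\bar v_1,\dots,\bar v_k$ to
(\ref{exp}) then gives
$c_k=\Delta_k(P_\gamma)/\Delta_{k-1}(P_\gamma)$.
On $\spn(f_1,\dots,f_k)$ we have $\bar v_k=\sum_{i\le k}s_i\bar u_i$, which
gives $s_k=\Delta_{k-1}(P^{-1})/\Delta_k(P^{-1})$.

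Take $\gamma=a^Nb^N$. Then
$P_\gamma=P\diag(\alpha_i^N)P^{-1}\diag(\beta_i^N)P$. By the Cauchy--Binet
formula,
\[
\Delta_j(P_\gamma)\sim\Delta_j(P)^2\,\Delta_j(P^{-1})
\prod_{i\le j}(\alpha_i\beta_i)^N\qquad(N\to\infty).
\]
For large $N$ each $\Delta_j(P_\gamma)$ has the sign of $\Delta_j(P^{-1})$,
as required. We fix this $\gamma$.

\head{Step 3} {\em Some element of $G$ violates $(*)$.}

\medskip
Fix $t\ne s_k$, of the same sign as $s_k$, such that $\Theta_t$ is
$\eta/2$-close to $\Theta_{s_k}$ on $X$. By Lemma 6 and Step 2, there is a
sequence of pairs $n,m\to\infty$ along which
$c_k\alpha_k^n\beta_k^m\to t$. All limits below are taken along it. We have
\begin{equation}\label{diff}
b^{-m}-\gamma a^n=\sum_j\beta_j^{-m}v_j\,f_j
-\sum_i\alpha_i^nu_i\,\bar\gamma e_i+O(1).
\end{equation}
Let $(\varepsilon_i)$ be the standard basis. Define an invertible linear
map $D=D_{n,m}$ by
\[
D(\bar\gamma e_i)=-\alpha_i^{-n}\varepsilon_i\quad(i<k),\qquad
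D(f_j)=\beta_j^m\varepsilon_j\quad(j\ge k).
\]
Then $\|D\|\to0$. By (\ref{exp}),
\[
D(\alpha_k^n\bar\gamma e_k)=
-\sum_{i<k}c_i(\alpha_k/\alpha_i)^n\varepsilon_i
+\sum_{j\ge k}c_j\alpha_k^n\beta_j^m\varepsilon_j
\ \longrightarrow\ t\varepsilon_k .
\]
The terms of (\ref{diff}) with $j<k$ or $i>k$ are bounded on $X$. Hence
\[
D(b^{-m}-\gamma a^n)\to\Theta_t\quad\text{uniformly on }X.
\]
Since $\|D\|\to0$, the lattice $D(\Z^d)$ eventually has a point $D\kappa$
in $B(z^*,\eta)$. By Step 1, the equation
$b^{-m}(x)-\gamma a^n(x)=\kappa$ has two solutions. They are fixed points
of $w=b^mT_\kappa\gamma a^n\in G$, where $T_\kappa$ is translation by
$\kappa$.

It remains to see that $\bar w=B^m\bar\gamma A^n$ is hyperbolic. A number
$\zeta$ is an eigenvalue of $\bar w$ exactly when
$D(\zeta B^{-m}-\bar\gamma A^n)$ is singular. By the same computation this
matrix converges, uniformly for $|\zeta|=1$, to the matrix with rows
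\[
\bar u_1,\dots,\bar u_{k-1},\quad\zeta\bar v_k-t\bar u_k,\quad
\zeta\bar v_{k+1},\dots,\zeta\bar v_d .
\]
Modulo the other rows, the $k$-th row is $(\zeta s_k-t)\bar u_k$. Since
$|t|\ne|s_k|$, the limit is invertible for all $|\zeta|=1$. So $\bar w$ is
eventually hyperbolic. This contradicts $(*)$ and proves Lemma 2. \done

\section{The defect is constant}

We prove Lemma 3. Put $q=d-k\ge1$ and
\[
\psi=(v_k,\dots,v_d):\R^d\to\R^{q+1},
\]
with coordinates $y_k,\dots,y_d$ on the target. Lemma 2 says that the image
under $\psi$ of a stable leaf of $a$ contains a hyperplane. Suppose it
contains one more point. We show that, after magnification by $b^{-m}$,
the image covers a $(q+1)$-dimensional box in an essential way. This is
impossible for a leaf of dimension $q$.

Suppose then that $\varphi(x_0)\ne r$. Let $L=\{u^+=u^+(x_0)\}$ and
$S_m=b^{-m}L$. The set $S_m$ is a level set of $u^+b^m$, and the
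homeomorphism $h_ab^m$ takes it to an affine subspace. So it is a retract
of $\R^d$ homeomorphic to $\R^q$.

On $L$ we have $\varphi=v_k-\sum_{j>k}s_jv_j+\text{const}$. By Lemma 2,
every value of $(v_{k+1},\dots,v_d)$ is attained at a point of $L$ where
$\varphi=r$. Thus $\psi(L)$ contains a hyperplane, and $\psi(S_m)$ contains
a hyperplane
\[
\Pi_m=\Big\{y:\ y_k=\sum_{j>k}s_j(\beta_j/\beta_k)^my_j
+\text{const}_m\Big\}.
\]
The direction of $\Pi_m$ tends to $\{y_k=0\}$. The set $\psi(S_m)$ also
contains the point $y^{(m)}=\psi(b^{-m}x_0)$, whose height above $\Pi_m$ is
$\beta_k^{-m}(\varphi(x_0)-r)$. Hence
\begin{equation}\label{far}
\operatorname{dist}(y^{(m)},\Pi_m)\to\infty .
\end{equation}
Write $N_R(E)$ for the open $R$-neighborhood of a set $E\subset\R^{q+1}$.

\head{Step 1} {\em There are a constant $C$ and, for large $m$, unit
vectors $\xi_{0,m},\dots,\xi_{q,m}$ with the following properties. They
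converge to a basis of $\R^{q+1}$ with no vector in $\{y_k=0\}$. If $R>0$
and $E$ is an affine subspace containing a line parallel to some
$\xi_{i,m}$, then every map of a sphere into $S_m\cap\psi^{-1}N_R(E)$
extends to a map of the ball into $S_m\cap\psi^{-1}N_{R+C}(E)$.}

\medskip
Define $J:\R^{q+1}\to\R^d$ by $J(y)=\sum_{j\ge k}y_jf_j$. By Zariski
density, choose $\delta_0,\dots,\delta_q\in G$ such that the pairs
$(\delta_i^{-1}a\delta_i,b)$ are in general position and the lines
\[
\bar\delta_i^{-1}\spn(e_1,\dots,e_k)\cap\spn(f_k,\dots,f_d)
\]
are independent. The maps $\pi_i=\bar u^-\bar\delta_iJ:\R^{q+1}\to\R^q$ are
then injective on $\{y_k=0\}$, and their kernels are independent lines.

The kernel of $\bar u^+B^m$ is $B^{-m}\spn(e_{k+1},\dots,e_d)$. It tends to
$\spn(f_{k+1},\dots,f_d)$, on which $\bar u^-\bar\delta_i$ is injective. By
Lemma 4, the maps $(u^+b^m,u^-\delta_i)$ are monotone for large $m$.

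Each $v_l$ differs by a bounded function from a linear function of $\Phi$.
So on $L$ we have $v_l=\sum_{j>k}M_{lj}v_j+O(1)$ for some constants
$M_{lj}$. For $l<k$ it follows that, on $S_m$,
\[
v_l=\sum_{j>k}M_{lj}(\beta_j/\beta_l)^mv_j+O(\beta_l^{-m}).
\]
Therefore $h_b=J_m\psi+O(1)$ on $S_m$, uniformly in $m$, for some linear
maps $J_m\to J$. Consequently
\[
u^-\delta_i=\pi_{i,m}\psi+O(1)\ \text{ on }S_m,\qquad
\pi_{i,m}=\bar u^-\bar\delta_iJ_m\to\pi_i .
\]
Choose convergent unit vectors $\xi_{i,m}$ spanning $\ker\pi_{i,m}$. Let
$p_{i,m}$ be the orthogonal projection onto $\xi_{i,m}^\perp$. Let
$F_{i,m}$ be $u^-\delta_i$ followed by the inverse of the restriction of
$\pi_{i,m}$ to $\xi_{i,m}^\perp$. These inverses are uniformly bounded, so
for some $C$ independent of $m$ we have
\[
|F_{i,m}-p_{i,m}\psi|\le C/2\quad\text{on }S_m .
\]
If $E$ contains a line parallel to $\xi_{i,m}$, then
$\operatorname{dist}(y,E)=\operatorname{dist}(p_{i,m}y,p_{i,m}E)$. So
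within $S_m$,
\[
\psi^{-1}N_R(E)\ \subset\ F_{i,m}^{-1}N_{R+C/2}(p_{i,m}E)\ \subset\
\psi^{-1}N_{R+C}(E).
\]
Lemma 5(b) applies to the middle set, and Step 1 follows.

\medskip
For large $m$ the vectors $\xi_{i,m}$ are transverse to $\Pi_m$. Change
their signs so that, starting from $y^{(m)}$, they point towards $\Pi_m$.
Consider the parallelepiped
\[
Q=\Big\{y^{(m)}+\sum_it_i\xi_{i,m}:\ 0\le t_i\le T\Big\},
\]
with center $o$. Put $R_0=1+(q+1)C$. Fix $T$ so large that, for all large
$m$, the distance from $o$ to the hyperplane of each facet exceeds
$R_0+qC$. Then, using (\ref{far}), fix $m$ so large that $Q$ misses
$\Pi_m$. We now drop $m$ from the notation.

\head{Step 2} {\em Every vertex of $Q$ lies in $N_{R_0}(\psi(S))$.}

\medskip
The initial vertex lies in $\psi(S)$. So it suffices to show that if $z$
and $z'=z+T\xi_i$ are vertices, and $|\psi(x)-z|<R$ for some $x\in S$, then
$z'\in N_{R+C}(\psi(S))$.

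The line $E$ from $z$ through $z'$ meets $\Pi$ beyond $z'$, at a point
$\psi(x')$ with $x'\in S$. By Step 1, $x$ and $x'$ are joined by a path in
$S$ whose image under $\psi$ lies in $N_{R+C}(E)$. Project this image
orthogonally to $E$. If the projection passes through $z'$, we are done.
Otherwise it starts beyond $z'$, and then $|\psi(x)-z'|\le|\psi(x)-z|<R$.

\head{Step 3} We define $\sigma:\partial Q\to S$ one skeleton at a time, so
that $\psi\sigma$ takes each $j$-dimensional face into the
$(R_0+jC)$-neighborhood of its affine hull. Step 2 does this for the
vertices. The affine hull of a face of dimension $j\ge1$ contains a line
parallel to some $\xi_i$, so Step 1 extends $\sigma$ from the boundary of
the face to the face.

If $z$ lies in a facet, then $z$ and $\psi\sigma(z)$ both lie in the
$(R_0+qC)$-neighborhood of its hyperplane. This is a convex set which
misses $o$. So $\psi\sigma$ is homotopic in $\R^{q+1}\setminus\{o\}$ to the
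inclusion of $\partial Q$, and it is non-zero on $H_q$. But it factors
through $S\setminus\psi^{-1}(o)$. This set is homeomorphic to an open
subset of $\R^q$, so its $q$-th homology vanishes. The contradiction proves
Lemma 3. \done

\section{Good pairs exist}

We prove Lemmas 1 and 6. The group $\Lambda=\bar G\cap SL(d,\Z)$ is Zariski
dense in $SL_d$. For $M\in\Lambda$, let $\lambda(M)\in\R^d$ list the
logarithms of the moduli of the eigenvalues in decreasing order. We use two
theorems.
\begin{itemize}
\item (Benoist \cite{B}.) The smallest closed cone $\mathcal L$ containing
$\lambda(\Lambda)$ is convex, and has non-empty interior in the hyperplane
$\sum\lambda_i=0$.
\item (Strong approximation \cite{MVW}.) $\Lambda$ maps onto
$SL(d,\Z/N\Z)$ whenever $N$ is a product of distinct, sufficiently large
primes.
\end{itemize}

\head{Proof of Lemma 1} Put
\[
\mathcal O_j=\{\lambda_1>\dots>\lambda_j>0>\lambda_{j+1}>\dots>\lambda_d\}.
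\]
Interior points of $\mathcal L$ have distinct coordinates and are dense in
$\mathcal L$. So the interior meets $\mathcal O_j$ if and only if $\bar G$
contains a hyperbolic matrix of index $j$, and this happens for some $j$.
If $d$ is odd, such a matrix and its inverse have different indices. In
all cases, then, the interior of $\mathcal L$ meets two of the sets
$\mathcal O_j$. Along a segment in the interior joining them, at most one
coordinate vanishes at a time. Hence the interior meets both
$\mathcal O_k$ and $\mathcal O_{k-1}$ for some $k$ with $2\le k\le d-1$.

It now suffices to prove the following claim, and to apply it first with
$j=k$, $K=\Q$ and then with $j=k-1$, $K=\Q(\alpha_1,\dots,\alpha_d)$.
{\em If $\mathcal L$ meets $\mathcal O_j$ and $K$ is a number field, then
some $M\in\Lambda$ has positive eigenvalues, $\lambda(M)\in\mathcal O_j$,
and characteristic polynomial with Galois group $S_d$ over $K$.}
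We follow the method of Prasad and Rapinchuk \cite{PR}.

Choose $M_0\in\Lambda$ with $\lambda(M_0)\in\mathcal O_j$. To each
partition of $d$ assign a different large prime $p$ which splits completely
in $K$. Assign also a matrix in $SL(d,\Z/p\Z)$ whose characteristic
polynomial is squarefree, with irreducible factors of the degrees given by
the partition. (Use the minimal polynomials of generators of the
corresponding finite fields, chosen with distinct norms whose product is
$1$.) Let $N$ be the product of these primes. The elements of $\Lambda$ with
the assigned reductions form a coset of a subgroup of finite index, so
they are Zariski dense. Choose one, $M_1$, whose leading principal minors
in the ordered eigenbasis of $M_0$ are non-zero.

Let $M=M_0^nM_1$, where $n$ is a large multiple of the order of $M_0$ modulo
$N$. Divide $\bigwedge^iM$ by the $n$-th power of the leading eigenvalue of
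$\bigwedge^iM_0$. The result converges to an operator of rank one with
non-zero trace. So $\lambda(M)=n\lambda(M_0)+O(1)$, which lies in
$\mathcal O_j$. Since $M\equiv M_1$ modulo $N$, Dedekind's theorem shows
that the Galois group over $K$ contains every cycle type. A subgroup of a
finite group which meets every conjugacy class is the whole group, so the
Galois group is $S_d$. The eigenvalues of $M$ have distinct moduli and are
therefore real. The matrix $M^2$ has all the required properties. \done

\head{Proof of Lemma 6} Let $K=\Q(\alpha_1,\dots,\alpha_d)$. If
$\log\alpha_k/\log\beta_k$ were rational, some power $\beta_k^n$ with
$n\ge1$ would lie in $K$. The Galois group over $K$ would then give
$\beta_k^n=\beta_1^n$, which is false.

By Kronecker's theorem, it remains to show that a rational covector $\nu$
which vanishes on $\ell$ is zero. The space $E=\spn(e_k,\dots,e_d)$ is
defined over $K$, and the Galois group over $K$ permutes the eigenlines of
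$B$ arbitrarily. So $\nu$ vanishes on each of the lines
\[
E\cap\spn(f_1,\dots,f_{k-1},f_j),\qquad k\le j\le d .
\]
By general position $\bar v_k,\dots,\bar v_d$ are coordinates on $E$, and
these lines are the axes. Thus $\nu$ vanishes on $E$, and in particular on
$e_d$. The Galois group over $\Q$ is transitive on the eigenlines of $A$,
so $\nu=0$. \done

This completes the proof of Theorem 2.

\section{The conjugacy is smooth}

We prove Proposition 2 with wave front sets, a tool brought to this
subject in \cite{FKS}. Recall that $(x,\xi)$, with $\xi\ne0$, lies outside
the wave front set $WF(f)$ of a function $f$ if the following holds: for
some smooth cutoff $\chi$ with $\chi(x)\neq0$, the Fourier transform of
$\chi f$ decays faster than any power on a conical neighborhood of $\xi$.
One has $WF(f_1+f_2)\subset WF(f_1)\cup WF(f_2)$, and $f$ is smooth if
$WF(f)$ is empty.

We use the following property of the stable foliation of a $C^\infty$
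Anosov diffeomorphism \cite{LMM}, \cite{FKS}. In a small foliation box, the
plaques are graphs of functions which are uniformly bounded in each $C^n$
norm. Lebesgue measure disintegrates into measures on the plaques, whose
densities are also uniformly bounded in each $C^n$ norm along the plaques.

Suppose that $f$ is continuous and constant on stable leaves, and that
$\xi$ does not vanish on the stable space $E^s(x)$. Then
$(x,\xi)\notin WF(f)$. Indeed, take $\chi$ with small support and $\xi'$ in
a narrow cone about $\xi$. The phase $y\mapsto\xi'(y)$ has gradient at
least $c|\xi'|$ along each plaque, for some $c>0$. Repeated integration by
parts along the plaques gives $\widehat{\chi f}(\xi')=O(|\xi'|^{-n})$ for
every $n$. The same holds for unstable leaves.

Now fix $(x,\xi)$ and consider the linear subspace
\[
\mathcal R=\{\nu\in(\R^d)^*:\ (x,\xi)\notin WF(\nu H)\}.
\]
Let $g\in G$ lift an Anosov element, and let $\bar E^s,\bar E^u$ be the
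stable and unstable spaces of $\bar g$. By (\ref{conj}), $H$ takes stable
and unstable leaves of $g$ into translates of $\bar E^s$ and $\bar E^u$.
The covector $\xi$ cannot vanish on both $E^s(x)$ and $E^u(x)$. So
$\mathcal R$ contains the annihilator of $\bar E^s$ or that of $\bar E^u$.
This applies to every conjugate of $g$. Hence a vector $z$ annihilated by
$\mathcal R$ satisfies $\bar Gz\subset\bar E^s\cup\bar E^u$, and Zariski
density gives $z=0$. Thus $\mathcal R=(\R^d)^*$ for every $(x,\xi)$, and
$H$ is $C^\infty$.

It remains to show that the Lipschitz function $\rho=|\det DH|$ on $\T^d$
has no zeros. It is not identically zero, by Sard's theorem. By
(\ref{conj}),
\[
\rho(gx)\,|\det Dg(x)|=\rho(x),
\]
so its zero set $Z$ is compact and $g$-invariant. Let $x\in Z$. The stable
leaf of $x$ is dense, so it contains a point $y$ with $\rho(y)>0$. Then
$\rho(g^ny)$ decays exponentially, so $|\det Dg^n(y)|$ grows exponentially.
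The two orbits are asymptotic, so $|\det Dg^n(x)|$ grows exponentially too.
In the same way, so does $|\det Dg^{-n}(x)|$. By the ergodic theorem, an
ergodic invariant measure on $Z$ would give $\log|\det Dg|$ an integral
both positive and negative. So $Z$ is empty. This proves Proposition 2, and
with it Theorem 1. \done

\section{Dimension three is rigid, and even dimensions are not}

\head{Proof of Theorem 3} An Anosov diffeomorphism of a $3$-manifold has
codimension one, so the manifold is $\T^3$ by \cite{F}, \cite{N}. Every
non-trivial element of $\Gamma$ has hyperbolic linear part. So $\Gamma$ is
isomorphic to its linear part $\bar G$, which is torsion free. Let
$\bf H$ be the identity component of the Zariski closure of $\bar G$, and
take $A\ne I$ in $\bar G\cap{\bf H}$.

The characteristic polynomial of $A$ has no root $\pm1$, so it is
irreducible and its Galois group contains a $3$-cycle. Let $\bf S$ be the
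maximal torus of $SL_3$ containing $A$. The $3$-cycle acts irreducibly on
the rational vector space spanned by the characters of $\bf S$. So $\bf S$
has no proper non-trivial subtorus defined over $\Q$, and therefore
${\bf S}\subset{\bf H}$. The set of roots of $\bf H$ is invariant under the
$3$-cycle, and the root spaces in any one orbit generate
$\mathfrak{sl}_3$. So ${\bf H}=SL_3$ or ${\bf H}={\bf S}$. In the first
case Theorem 1 applies.

In the second case $\bar G$ normalizes the cubic field $\Q[A]$. Identify
$\Q^3$ with this field. Each element of $\bar G$ has the form
$x\mapsto c\,\sigma(x)$, where $\sigma$ is a field automorphism. If
$\sigma\ne1$, the cube of this element is multiplication by the norm of
$c$, which must be $\pm1$. This is impossible, since $\bar G$ is torsion
free. So $\bar G$ is a non-cyclic torsion free group of units of a cubic
field. It is therefore isomorphic to $\Z^2$ and has finite index in the
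centralizer of $A$. Rodriguez Hertz \cite{RH} proved that Anosov
$\Z^2$-actions with such a linear part are $C^\infty$ conjugate to affine
actions. \done

\begin{prop}
For every even $d$, there is a totally Anosov action of a free group on
$\T^d$, with Zariski dense linear part, which is not topologically
conjugate to an affine action.
\end{prop}

\head{Proof} Take a hyperbolic matrix $A_1\in SL(d,\Z)$ of index $d/2$.
Choose conjugates $A_2,\dots,A_n$ in $SL(d,\Z)$ with two properties. The
$2n$ stable and unstable spaces are pairwise transverse, and the identity
components of the Zariski closures of the groups $\langle A_i\rangle$
generate $SL_d$. This can be done one matrix at a time: since $SL_d$ is
simple, a generic conjugate enlarges any proper subgroup generated so far.
For each $N\ge1$ the matrices $A_i^N$ then generate a Zariski dense group.

For $s\in\{A_i^{\pm N}\}$, let $C_s$ be a fixed narrow cone about the
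unstable space of $s$. If $N$ is large, then for every $s'\ne s^{-1}$ the
map $s$ takes $C_{s'}$ strictly inside $C_s$ and more than doubles the
length of its vectors. This persists under $C^1$ small perturbations of the
generators. By the cone criterion, every non-trivial cyclically reduced
word in the perturbed generators is Anosov. Hence so is every non-trivial
element of the free group.

Keep $A_1^N$, and replace $A_2^N$ by a nearby diffeomorphism which is not
affine. Suppose that $H$ lifts a conjugacy to an affine action. We may
assume that $\bar H=I$. The uniqueness in Section 2, applied to $A_1^N$,
shows that $H$ is a translation. Then the perturbed generator is affine, a
contradiction. \done

\end{document}
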